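\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Gh}{\hat{G}}
\newcommand{\Wc}{\check{W}}
\newcommand{\Hc}{\check{H}}
\newcommand{\ec}{\check{\eta}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Uniqueness of the representation of the Vertex Reinforced Jump Process on $\Z^d$ for all reinforcement strengths}
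\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on $\Z^d$, for every $d$ and every constant initial conductance, the time-changed Vertex Reinforced Jump Process (VRJP) is a mixture of Markov jump processes in exactly one way, and that the associated Martin boundary is trivial in the whole transient phase. This answers a question of Gerard \cite{Ger}. The main step holds on any graph: if the VRJP is almost surely transient, then the martingale of Sabot and Zeng has bounded moments of all orders. On $\Z^d$, this was conjectured in \cite{BLPS}. The same estimate shows that the VRJP is recurrent at its critical point on vertex-transitive graphs, including $\Z^d$. We also describe all representations on an arbitrary graph, and show that uniqueness is equivalent to a Liouville property.
\end{abstract}

\section{Introduction}

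The subject of this paper is the set of random environments that represent the Vertex Reinforced Jump Process (VRJP) on an infinite graph. A recurrent trajectory reveals its environment, but a transient one does not, so different environments may produce the same process. We want to decide when this happens.

Consider an infinite, connected, locally finite graph $\G=(V,E)$, with positive conductances $W_{i,j}=W_{j,i}$ on its edges, and set $W_{i,j}=0$ when $i\not\sim j$. The VRJP $(Y_s)_{s\geq0}$, first studied by Davis and Volkov \cite{DavVol}, moves from $i$ to $j$ at time $s$ with rate
\[W_{i,j}L_j(s),\qquad L_j(s)=1+\int_0^s\ind_{\{Y_u=j\}}du.\]
We write $Z$ for the same process run with the clock $t=\sum_i(L_i(s)^2-1)$.

In \cite{SabTar}, Sabot and Tarrès proved that on a finite graph $Z$ is a mixture of Markov jump processes. In \cite{SabTarZen}, Sabot, Tarrès and Zeng expressed the mixture through a random Schrödinger operator $H_\beta$. In \cite{SabZen}, Sabot and Zeng obtained a representation on infinite graphs. It involves an $H_\beta$-harmonic function $\psi$, which is the limit of a martingale and is positive exactly when the process is transient. On $\Z^d$ with $d\geq3$ and constant $W$, the VRJP is recurrent for small $W$, and transient for large $W$ by the estimates of Disertori, Spencer and Zirnbauer (see \cite{DSZ}, \cite{SabTar}). In \cite{Pou}, Poudevigne proved a monotonicity theorem, which shows that a single critical value $W_c$ separates the two regimes.

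In \cite{Ger}, Gerard showed that the representation on $\Z^d$ is unique in the recurrent case and for $W$ large enough, while a regular tree carries infinitely many representations in the transient case. For large $W$, he proved that the Martin boundary of a walk associated with $\psi$ is trivial, and he asked whether this holds whenever the VRJP on $\Z^d$ is transient.

Gerard's argument requires high moments of $\psi$. In \cite{Rap}, Rapenne proved that in the transient phase the martingale is uniformly integrable on $\Z^d$, and bounded in every $L^p$ on trees. In \cite{BLPS}, Berger, Legrand, Poudevigne and Sabot obtained a moment of order $1+\delta$ on the half-space. They also obtained all moments on $\Z^d$ when $d\geq4$ and $W$ is above the slab critical point, so that Gerard's argument extends to this range. They conjectured that all moments are finite for $d\geq3$ and $W>W_c$, and predicted recurrence at $W_c$.

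We prove these two statements, and deduce uniqueness on $\Z^d$ for all $d$ and $W$. The moments of $\psi(x)$ are governed by the tail of the total local time at $x$. When this local time is large, the process has strongly reinforced a big ball around $x$, and it has not decreased any conductance. By monotonicity, it is then unlikely to double its local time at $x$ before escaping. The tail therefore decays faster than any power.

We also classify the representations on an arbitrary graph. This extends uniqueness to Cayley graphs of subexponential growth. It also gives a negative answer to a second question of \cite{Ger}: on regular trees, some representations cannot be obtained from boundary conditions.

\section{Statement of the results}

\subsection{Previous results}

We denote by $B(x,m)$ the closed ball for the graph distance. Let $\nu_V^W$ be the distribution of the potential $\beta=(\beta_i)_{i\in V}$ of \cite{SabZen}, and let $\P^W$, $\E^W$ (or $\P$, $\E$) be the corresponding probability and expectation. It is characterised by
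\begin{equation}\label{eq:laplace}
\E^W\big[e^{-\la\lambda,\beta\ra}\big]=e^{-\sum_{\{i,j\}\in E}W_{i,j}(\sqrt{(1+\lambda_i)(1+\lambda_j)}-1)}\prod_{i\in V}\frac1{\sqrt{1+\lambda_i}}
\end{equation}
for finitely supported $\lambda\geq0$. Set $H_\beta=2\beta-W$. For finite $U\subset V$, the matrix $(H_\beta)_{U,U}$ is a.s.\ positive definite. We call $\Gh_U$ its inverse, extended by $0$ outside $U\times U$, and $\psi_U$ the positive function such that
\[H_\beta\psi_U=0\mbox{ on }U,\qquad\psi_U=1\mbox{ on }V\setminus U.\]

Fix a starting point $i_0$. A \emph{representation} of the VRJP is a probability distribution $\calR$ on nonnegative jump rates $r=(r_{i,j})_{i\sim j}$, such that $Z$ started at $i_0$ is the mixture under $\calR(dr)$ of the Markov jump processes with rates $r$. We identify a process with its sequence of positions and holding times, so that explosion plays no role. We write $r_i=\sum_{j\sim i}r_{i,j}$.

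\begin{thm}[Theorem 1 and Proposition 3 in \cite{SabZen}]\label{thm:SZ}
Let $(V_n)$ be an increasing sequence of finite connected sets with union $V$.
\begin{itemize}
\item[(i)] Almost surely, $\Gh_{V_n}$ increases to a finite limit $\Gh$. For each $x$, $\psi_{V_n}(x)$ is a martingale for the filtration $\sigma(\beta_{V_n})$. Its limit $\psi$ satisfies $H_\beta\psi=0$.
\item[(ii)] Let $\gamma$ be a $\Gamma(1/2,1)$ variable independent of $\beta$, and $G(i,j)=\Gh(i,j)+\frac1{2\gamma}\psi(i)\psi(j)$. The distribution $\calR_{st}$ of the rates $\frac12W_{i,j}G(i_0,j)/G(i_0,i)$ is a representation, called the standard representation.
\item[(iii)] Almost surely, either $\psi\equiv0$ and this environment is recurrent, or $\psi>0$ everywhere and it is transient.
\item[(iv)] If $\G$ is vertex-transitive and $W$ is constant, the distribution of $\psi$ is invariant under automorphisms, and one of the two cases in (iii) has probability one.
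\end{itemize}
\end{thm}

\begin{thm}[Monotonicity, \cite{Pou}]\label{thm:mono}
If $W\leq W'$ on every edge, then for all finite $U$, all $x$ and all convex $f:(0,\infty)\to\R_+$,
\[\E^{W'}[f(\psi_U(x))]\leq\E^{W}[f(\psi_U(x))].\]
Moreover, if the electrical network $(\G,W)$ is recurrent, then so is the VRJP.
\end{thm}

On a vertex-transitive graph with constant conductances, there is thus $W_c\in[0,\infty]$ such that the VRJP is a.s.\ recurrent for $W<W_c$ and a.s.\ transient for $W>W_c$. It is known from \cite{SabTar} that $W_c>0$.

When $\psi>0$, we follow \cite{Ger} and denote by $\Delta^\psi$ the Laplacian of the conductances
\[c^\psi_{i,j}=W_{i,j}\psi(i)\psi(j).\]
A function $\varphi$ is $\Delta^\psi$-harmonic exactly when $H_\beta(\psi\varphi)=0$.

\subsection{Main results}

\subsubsection{Representations of the VRJP on $\Z^d$}

\begin{thm}\label{thm:zd}
Let $d\geq1$, and endow $\Z^d$ with any constant conductance $W>0$.
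\begin{itemize}
\item[(i)] The standard representation is the only representation of the VRJP.
\item[(ii)] If the VRJP is transient, then a.s.\ every nonnegative $H_\beta$-harmonic function is a multiple of $\psi$, and the Martin boundary of $\Delta^\psi$ is a single point.
\end{itemize}
For $d\geq3$, both conclusions also hold for arbitrary conductances with $W_c<\inf_eW_e\leq\sup_eW_e<\infty$.
\end{thm}

\subsubsection{Moments of $\psi$ and the critical point}

Theorem \ref{thm:zd} rests on the following result, which needs no symmetry and no bound on the degrees or conductances.

\begin{thm}\label{thm:mom}
Assume that the VRJP on $(\G,W)$ is a.s.\ transient. Then for all $x\in V$ and $p\in\R$,
\[\sup_U\E[\psi_U(x)^p]<\infty,\]
where the supremum is over finite connected sets containing $x$.
\end{thm}

On $\Z^d$, this is the moment conjecture of \cite{BLPS}. As explained there, a bound in $L^3$ implies an invariance principle for the time-changed VRJP, which therefore holds for all $W>W_c$.

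The proof gives a criterion in finite volume, from which we deduce that the transient phase is open.

\begin{thm}\label{thm:crit}
Let $\G$ be vertex-transitive, with constant conductances. Then $W_c<\infty$ if and only if the simple random walk on $\G$ is transient. In that case, the VRJP is a.s.\ recurrent at $W=W_c$.
\end{thm}

Recurrence at $W_c$ was known on regular trees \cite{BasSin}. Finiteness of $W_c$ was known on $\Z^d$, $d\geq3$, and on non-amenable graphs \cite{ACK}. Our proof does not use \cite{DSZ}.

\subsubsection{All representations on a general graph}

We say that $\varphi$ is $r$-harmonic if $\sum_jr_{i,j}\varphi(j)=r_i\varphi(i)$ for all $i$. For positive $\varphi$, we then write $r^\varphi_{i,j}=r_{i,j}\varphi(j)/\varphi(i)$ for the Doob transform. An environment is \emph{Liouville} if its bounded harmonic functions are constant.

Theorem 2.3 of \cite{Ger} gives a necessary form for a representation, in terms of a random harmonic function. The next result determines which harmonic functions occur.

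\begin{thm}\label{thm:class}
Let $(\G,W)$ and $i_0$ be arbitrary.
\begin{itemize}
\item[(i)] Consider the random pairs $(r,\varphi)$ such that $r\sim\calR_{st}$, $\varphi$ is positive and $r$-harmonic, $\varphi(i_0)=1$, and
\[\E[\varphi(i)\mid r]=1\quad\mbox{for all }i\in V.\]
Taking the distribution of $r^\varphi$ defines a bijection from the distributions of such pairs onto the representations.
\item[(ii)] The representation is unique if and only if $\calR_{st}$-almost every environment is Liouville.
\item[(iii)] If the VRJP is a.s.\ transient, the representation is unique if and only if $\Delta^\psi$ is a.s.\ Liouville.
\end{itemize}
\end{thm}

\begin{prop}\label{prop:cayley}
Let $\G$ be a Cayley graph of an infinite finitely generated group, with constant conductances $W$. If the group has subexponential growth, the representation is unique for all $W$. If it is non-amenable, the representation is unique if and only if $W\leq W_c$.
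\end{prop}

On trees, Gerard asked whether every representation arises from boundary conditions indexed by a partition of the ends, or as a limit of such representations. These are all weak limits of mixing measures of finite graphs.

\begin{prop}\label{prop:tree}
Let $\G$ be a regular tree of degree at least $3$, let $W>W_c$, and let $i\sim i_0$. There is a representation under which
\[\E\big[(2r_{i_0,i}/W)^2\big]>1+1/W.\]
This inequality fails for the mixing measure of the VRJP started at $i_0$ on any finite connected graph containing the edge $\{i_0,i\}$ with conductance $W$. It also fails for all mixtures and weak limits of such measures.
\end{prop}

\subsection{Open questions}

Proposition \ref{prop:cayley} leaves out amenable groups of exponential growth. For these groups and $W>W_c$, we do not know whether the criterion of Theorem \ref{thm:class} (iii) is equivalent to the Liouville property of the simple random walk, or even whether it is independent of $W$.

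\subsection{Organisation of the paper}

Section \ref{s:pre} gathers identities in finite volume. Theorem \ref{thm:mom} is proved in Section \ref{s:mom}, and Theorem \ref{thm:class} in Section \ref{s:class}. We combine them with a Harnack inequality in Section \ref{s:zd} to treat $\Z^d$. Section \ref{s:crit} deals with the critical point, and Section \ref{s:ex} with Cayley graphs and trees.

\section{Technical prerequisite}\label{s:pre}

The facts in this section come from \cite{SabTar}, \cite{SabTarZen} and \cite{SabZen}, or follow quickly from these papers. We prove them in the form that we need.

\subsection{The random potential $\beta$ and effective weights}

For $w>0$, let $\IG(w)$ be the inverse Gaussian distribution with density $\sqrt{w/(2\pi a^3)}\,e^{-w(a-1)^2/(2a)}$ on $(0,\infty)$. If $A\sim\IG(w)$, then for $\lambda\geq0$ and $f\geq0$,
\begin{equation}\label{eq:IG}
\E[e^{-\lambda wA/2}]=e^{-w(\sqrt{1+\lambda}-1)},\qquad\E[f(1/A)]=\E[Af(A)].
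\end{equation}
For an integer $p\geq0$, $\E[A^{-p}]=\E[A^{p+1}]$ is a polynomial of degree $p$ in $1/w$. The first three moments of $A$ are $1$, $1+1/w$ and $1+3/w+3/w^2$. The change of variables $y=(1-a)\sqrt{w/a}$ gives $\P[A\leq1/2]\geq\P[N\geq\sqrt{w/2}]$, with $N$ a standard Gaussian variable. Hence there is a universal constant $c_0$ such that
\begin{equation}\label{eq:c0}
e^{-w}\leq c_0\,\E[(1-A)^+]\quad\mbox{for all }w>0.
\end{equation}

Set $W_i=\sum_jW_{i,j}$. By \eqref{eq:laplace} and analytic continuation,
\begin{equation}\label{eq:marg}
\E[e^{-\lambda\beta_i}]=\frac{e^{-W_i(\sqrt{1+\lambda}-1)}}{\sqrt{1+\lambda}}\quad(\lambda>-1),\qquad\E[2\beta_i]=1+W_i.
\end{equation}

\begin{prop}[\cite{SabZen}, \cite{LetWes}]\label{prop:cond}
Let $U$ be a finite set, $W$ a symmetric matrix on $U$ with nonnegative entries, and $\eta\in\R_+^U$. Then
\[\nu_U^{W,\eta}(d\beta)=\ind_{\{H_\beta>0\}}\Big(\frac2\pi\Big)^{|U|/2}e^{-\frac12\la\ind,H_\beta\ind\ra-\frac12\la\eta,H_\beta^{-1}\eta\ra+\la\eta,\ind\ra}\frac{d\beta}{\sqrt{\det H_\beta}}\]
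is a probability distribution. If $K\subset U$ and $U'=U\setminus K$, then conditionally on $\beta_{U'}$, $\beta_K$ has distribution $\nu_K^{\Wc,\ec}$, where
\[\Wc=W_{K,K}+W_{K,U'}\Gh_{U'}W_{U',K},\qquad\ec=\eta_K+W_{K,U'}\Gh_{U'}\eta_{U'}.\]
\end{prop}

Diagonal entries of $W$ only translate $\beta$, and do not affect the distribution of $H_\beta$.

Let now $K\subset U$ be nonempty finite subsets of $V$. Under $\nu_V^W$, $\beta_U$ has distribution $\nu_U^{W_{U,U},\eta}$ with $\eta_i=\sum_{j\notin U}W_{i,j}$ (see \cite{SabZen}). Define $\Wc$ and $\ec$ as above, and $\Hc=2\beta_K-\Wc$. Taking Schur complements gives
\begin{equation}\label{eq:schur}
(\Gh_U)_{K,K}=\Hc^{-1},\qquad(\psi_U)_K=\Hc^{-1}\ec.
\end{equation}
We define the effective weight $C_U(K)$ between $K$ and $V\setminus U$, and a companion quantity, by
\[C_U(K)=\sum_{a\in K}\ec_a>0,\qquad Q_U(K)=\sum_{a\in K}\ec_a\psi_U(a).\]
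Note that $C_U(K)$ is a function of $\beta_{U\setminus K}$, and that its distribution does not depend on the conductances of the edges with both ends in $K$.

\begin{lem}\label{lem:IG}
Conditionally on $\beta_{U\setminus K}$, the ratio $Q_U(K)/C_U(K)$ has distribution $\IG(C_U(K))$.
\end{lem}

\begin{proof}
We argue as in Lemma 8.1 of \cite{Ger}. We have $Q_U(K)=\la\ec,\Hc^{-1}\ec\ra$. Since $\nu_K^{\Wc,\sqrt{1+\lambda}\,\ec}$ has mass one,
\[\E[e^{-\lambda Q_U(K)/2}\mid\beta_{U\setminus K}]=e^{-C_U(K)(\sqrt{1+\lambda}-1)}.\]
We conclude with \eqref{eq:IG}.
\end{proof}

For $K=\{x\}$, we write $C_U(x)$. Then $\psi_U(x)=C_U(x)\Gh_U(x,x)$ has conditional distribution $\IG(C_U(x))$, and in particular
\begin{equation}\label{eq:var}
\E[\psi_U(x)]=1,\qquad\E[\psi_U(x)^2]-1=\E[1/C_U(x)]=\E[\Gh_U(x,x)].
\end{equation}
Let $x=x_0,\dots,x_k$ be a self-avoiding path whose only vertex outside $U$ is $x_k$. Keeping one term in the expansion of $\Gh_{U\setminus\{x\}}$ as a sum over paths, we get
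\begin{equation}\label{eq:path}
C_U(x)\geq W_{x_0,x_1}\prod_{j=1}^{k-1}\frac{W_{x_j,x_{j+1}}}{2\beta_{x_j}}.
\end{equation}
Thus for fixed $U$, all positive and negative moments of $\psi_U(x)$ are finite.

\subsection{The VRJP with wired boundary condition}\label{s:wired}

Let $\G_U$ be the finite graph obtained by merging $V\setminus U$ into one vertex $\delta$, with $W_{i,\delta}=\eta_i$. Take a potential with distribution $\nu_{U\cup\{\delta\}}^{W,0}$ on $\G_U$, and let $G_U$ be the inverse of the associated operator. By \cite{SabTarZen} and \cite{SabZen}, the restriction $\beta_U$ has the same distribution as under $\nu_V^W$, and for $i,j\in U$,
\begin{equation}\label{eq:GU}
\psi_U(i)=\frac{G_U(\delta,i)}{G_U(\delta,\delta)},\qquad G_U(i,j)=\Gh_U(i,j)+\frac1{2\gamma}\psi_U(i)\psi_U(j),
\end{equation}
where $\gamma\sim\Gamma(1/2,1)$ is independent of $\beta_U$. By \cite{SabTar} and \cite{SabTarZen}, the process $Z$ on $\G_U$ started at $x\in U$ is the mixture of Markov processes with rates
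\[r_{i,j}=\frac{W_{i,j}}2\frac{\Psi(j)}{\Psi(i)},\qquad\mbox{where }\Psi(i)=\frac{G_U(x,i)}{G_U(x,\delta)}.\]
These rates satisfy $r_i\leq\beta_i$ and $r_{i,j}r_{j,i}=W_{i,j}^2/4$.

We denote by $P_x^W$, $E_x^W$ (or $P_x$, $E_x$) the joint distribution of the potential and the process, by $(\F_s)$ the filtration of $Y$ alone, and by $\tau$ the hitting time of $\delta$. The time spent by $Z$ at $i$ is $L_i^2-1$, and $\Psi^2$ is a reversible measure. The ergodic theorem thus gives $\Psi(i)=\lim_{s\to\infty}L_i(s)/L_\delta(s)$. We extend $\Psi$ by $1$ on $V\setminus U$.

\begin{lem}\label{lem:walk}
For $x\in U$, $f\geq0$ measurable and $\ell\geq1$,
\[E_x[f(\Psi)]=\E[\psi_U(x)f(\psi_U)],\qquad P_x[L_x(\tau)>\ell]=\E\big[e^{-(\ell-1)C_U(x)}\big].\]
\end{lem}

\begin{proof}
Condition on $\beta_{U\setminus\{x\}}$, and write $C=C_U(x)$. By Proposition \ref{prop:cond}, the restriction of $G_U$ to $\{x,\delta\}$ is distributed as the Green function of a single edge with conductance $C$. By symmetry, $1/\Psi(x)=G_U(x,\delta)/G_U(x,x)$ has the same distribution $\IG(C)$ as $\psi_U(x)$. Both $\Psi$ and $\psi_U$ are $H_\beta$-harmonic on $U\setminus\{x\}$ and equal to $1$ at $\delta$, so they are the same function of their value at $x$. The first identity now follows from \eqref{eq:IG}.

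Let $\chi$ be $H_\beta$-harmonic on $U\setminus\{x\}$, with $\chi(x)=0$ and $\chi(\delta)=1$, so that $C=\sum_jW_{x,j}\chi(j)$. Given the environment, the probability of hitting $\delta$ before $x$ from $j$ is $\chi(j)/\Psi(j)$. Hence $L_x(\tau)^2-1$ is exponential with parameter
\[\sum_jr_{x,j}\frac{\chi(j)}{\Psi(j)}=\frac{C}{2\Psi(x)}.\]
The second identity is \eqref{eq:IG} with $A=1/\Psi(x)$ and $\lambda=\ell^2-1$.
\end{proof}

\begin{lem}\label{lem:restart}
Let $T$ be a stopping time of $Y$. On $\{T<\tau\}$, set $W'_{i,j}=W_{i,j}L_i(T)L_j(T)$, with $L_i(T)=1$ outside $U$. On this event and conditionally on $\F_T$, the process $Y_{T+\cdot}$ is a time change of a VRJP with conductances $W'$ started at $Y_T$, whose local times are $L'_i=L_i(T+\cdot)/L_i(T)$. Its field $\Psi'$ satisfies $\Psi(i)=L_i(T)\Psi'(i)$.
\end{lem}

\begin{proof}
This is the rescaling of Appendix B in \cite{SabTarZen}. After time $T$, divide the time spent at each vertex $i$ by $L_i(T)$. With this clock, the time spent at $i$ is $L'_i-1$, and the rate from $i$ to $j$ is $L_i(T)W_{i,j}L_j(T)L'_j$. The last claim follows from $\Psi(i)=\lim L_i/L_\delta$ and $L_\delta(T)=1$.
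\end{proof}

\section{Moments in the transient phase: Proof of Theorem \ref{thm:mom}}\label{s:mom}

For $K\subset V$ and $M\geq1$, let $W^{K,M}$ be obtained from $W$ by multiplying by $M$ the conductances of the edges with both ends in $K$.

\subsection{A criterion in finite volume}

\begin{prop}\label{prop:key}
Let $p\geq1$ be an integer, and $\epsilon_p=2^{-p-1}/c_0$. Let $K=B(x,m)$, $M\geq1$, and let $\Lambda$ be such that $W_i\leq\Lambda$ and $W_{i,j}\geq1/\Lambda$ for all neighbours $i,j\in K$. If $U\supset K$ is finite and
\begin{equation}\label{eq:crit}
\E^{W^{K,M}}\big[(1-\psi_U(x))^+\big]\leq\epsilon_p,
\end{equation}
then
\[\E^W[\psi_U(x)^{-p}]=\E^W[\psi_U(x)^{p+1}]\leq D,\]
where $D$ depends only on $p,m,|K|,M$ and $\Lambda$. If $m=0$, then $D$ depends only on $p$.
\end{prop}

We work on $\G_U$. Let $T_\ell$ be the time at which $L_x$ reaches $\ell$, which is a.s.\ finite. We first check that by this time the whole of $K$ has been reinforced.

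\begin{lem}\label{lem:ball}
Let $m\geq1$. There are $c_1,c_2>0$, depending only on $m,|K|,M$ and $\Lambda$, such that for $\ell\geq1$,
\[b(\ell):=P_x\Big[\min_{j\in K}L_j(T_\ell)<M\Big]\leq c_1e^{-\ell^{c_2}}.\]
\end{lem}

\begin{proof}
Set $\rho=(\ell^2-1)^{1/(m+1)}$ and $t_k=\rho^{m+1-k}$ for $0\leq k\leq m$. We may assume that $\rho$ is large, and in particular that $\rho\geq M^2$. Let $l_j=L_j(T_\ell)^2-1$ be the local times of $Z$, so that $l_x=t_0$.

On the event considered, there are $k\leq m$ and a vertex $j$ at distance $k$ from $x$ such that $l_j<t_k$. Choose $k$ minimal. Then $k\geq1$, and $j$ has a neighbour $i\in K$ with $l_i\geq\rho t_k$.

Given the environment, construct $Z$ from independent Poisson processes $N_{u,v}$ with rates $r_{u,v}$: the process jumps from $u$ to $v$ when its local time at $u$ reaches a point of $N_{u,v}$. Let $N_j=\sum_vN_{j,v}$. At time $T_\ell$ the process is at $x$, so it has left $j$ as often as it has entered it. Therefore
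\begin{equation}\label{eq:poisson}
N_{i,j}(\rho t_k)\leq N_{i,j}(l_i)\leq N_j(l_j)\leq N_j(t_k).
\end{equation}

Fix the pair $(i,j)$, and suppose that $\max_K\beta\leq\rho^{1/3}$. Then $r_j\leq\rho^{1/3}$ and $r_{i,j}=W_{i,j}^2/(4r_{j,i})\geq\rho^{-1/3}/(4\Lambda^2)$. The first variable in \eqref{eq:poisson} is thus Poisson with mean at least $\rho^{2/3}t_k/(4\Lambda^2)$, and the last one is Poisson with mean at most $\rho^{1/3}t_k$. Comparing both with $\rho^{1/2}t_k$, Chernoff's bound shows that \eqref{eq:poisson} has probability at most $2e^{-\rho^{1/2}}$ for large $\rho$.

Finally, \eqref{eq:marg} gives $\P[\beta_u>\rho^{1/3}]\leq\sqrt2\,e^{\Lambda-\rho^{1/3}/2}$ for $u\in K$. A union bound over $u$ and $(i,j)$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $S(\ell)=P_x[L_x(\tau)>\ell]=P_x[T_\ell<\tau]$. We apply Lemma \ref{lem:restart} at time $T_\ell$. On $\{T_\ell<\tau\}$, we have $L_x(\tau)>2\ell$ exactly when the new local time $L'_x$ exceeds $2$ before $\delta$ is hit. By Lemma \ref{lem:walk}, Lemma \ref{lem:IG} and \eqref{eq:c0}, on this event
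\[P_x[L_x(\tau)>2\ell\mid\F_{T_\ell}]=\E^{W'}\big[e^{-C_U(x)}\big]\leq c_0\,\E^{W'}\big[(1-\psi_U(x))^+\big].\]
If moreover $\min_KL_j(T_\ell)\geq M$, then $W'\geq W^{K,M}$ on every edge. By Theorem \ref{thm:mono} and \eqref{eq:crit}, the right-hand side is then at most $2^{-p-1}$. Hence
\begin{equation}\label{eq:double}
S(2\ell)\leq2^{-p-1}S(\ell)+b(\ell)\qquad(\ell\geq1).
\end{equation}
When $m=0$ we have $W^{K,M}=W\leq W'$ in all cases, and \eqref{eq:double} holds with $b=0$.

By induction and Lemma \ref{lem:ball},
\[2^{(p+1)k}S(2^k)\leq1+\sum_{j\geq0}2^{(p+1)(j+1)}b(2^j)<\infty.\]
Since $S$ is nonincreasing, $S(\ell)\leq D'\ell^{-p-1}$ for a constant $D'$ with the announced dependence. For $1\leq q\leq p$, Lemma \ref{lem:walk} gives
\[\E[C_U(x)^{-q}]=\frac1{\Gamma(q)}\int_0^\infty s^{q-1}S(1+s)\,ds\leq\frac{D'}{\Gamma(q)}.\]
Conditionally on $C_U(x)$, the moments of $\psi_U(x)$ of orders $-p$ and $p+1$ are the same polynomial of degree $p$ in $1/C_U(x)$. The result follows.
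\end{proof}

\subsection{Transience implies the criterion}

\begin{lem}\label{lem:start}
Assume that the VRJP on $(\G,W)$ is a.s.\ transient. For $x\in V$ and $\epsilon>0$, there are $m,M\geq1$ such that, with $K=B(x,m)$,
\[\E^{W^{K,M}}\big[(1-\psi_U(x))^+\big]\leq\epsilon\]
for all finite connected $U\supset K$.
\end{lem}

\begin{proof}
By the martingale property and Jensen's inequality, the left-hand side is nondecreasing in $U$. So we only consider $U=V_n:=B(x,n)$, with $n\geq m$. We write $C=C_U(K)$ and $Q=Q_U(K)$.

We first choose $m$, working with the conductances $W$. Let $B=V_{m-1}$. Define a vector $\chi$ on $K$ by $\chi_a=\sum_{i\in B}\Gh_B(x,i)W_{i,a}$ for $a\in K\setminus B$, and $\chi_a=0$ for $a\in B$. Since $H_\beta\psi_U=0$ on $B$, and by the Schur complement formula,
\[\psi_U(x)=\la\chi,\psi_U\ra,\qquad\Gh_U(x,x)-\Gh_B(x,x)=\la\chi,\Gh_U\chi\ra.\]
By \eqref{eq:schur} and the Cauchy--Schwarz inequality,
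\[\psi_U(x)^2=\la\chi,\Gh_U\ec\ra^2\leq\la\chi,\Gh_U\chi\ra\la\ec,\Gh_U\ec\ra\leq\big(\Gh(x,x)-\Gh_B(x,x)\big)Q.\]
As a result,
\[Q\geq\xi_m:=\frac{\inf_k\psi_{V_k}(x)^2}{\Gh(x,x)-\Gh_{V_{m-1}}(x,x)}.\]
Transience means that $\psi(x)>0$ a.s., so $\xi_m\to\infty$ a.s. Since $\E[Q\mid C]=C$ by Lemma \ref{lem:IG}, for all $t>0$ we have
\[\P[C\leq t]\leq\P[\xi_m\leq t^2]+1/t.\]
Hence $C\to\infty$ in probability as $m\to\infty$, uniformly in $n\geq m$. By Lemma \ref{lem:IG} again, we can fix $m$ so that for all $n\geq m$,
\begin{equation}\label{eq:avg}
\E\big[(1-Q/C)^+\big]\leq\E\big[\min(1,C^{-1/2})\big]\leq\epsilon/2.
\end{equation}
The distribution of $C$ does not depend on the conductances inside $K$. So \eqref{eq:avg} remains true with the conductances $W^{K,M}$, for every $M$.

We now choose $M$, working with $W^{K,M}$. For $i\in K$, harmonicity gives $2\beta_i\geq M\sum_{j\in K}W_{i,j}\psi_U(j)/\psi_U(i)$. We sum over $i\in K$ and take expectations using \eqref{eq:marg}:
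\[M\sum_{\{i,j\}\subset K}W_{i,j}\,\E^{W^{K,M}}\Big[\frac{\psi_U(i)}{\psi_U(j)}+\frac{\psi_U(j)}{\psi_U(i)}-2\Big]\leq|K|+\sum_{i\in K,\,j\notin K}W_{i,j}.\]
The integrands are nonnegative, and the right-hand side depends on neither $M$ nor $n$. Since $K$ is connected, $\zeta=\psi_U(x)/\max_K\psi_U\in(0,1]$ tends to $1$ in probability as $M\to\infty$, uniformly in $n$. Fix $M$ so that $\E^{W^{K,M}}[1-\zeta]\leq\epsilon/2$ for all $n$.

The ratio $Q/C$ is an average of values of $\psi_U$ on $K$, so $\psi_U(x)\geq\zeta Q/C$. Therefore
\[(1-\psi_U(x))^+\leq(1-\zeta)+(1-Q/C)^+,\]
and we conclude with \eqref{eq:avg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mom}]
For an integer $p\geq1$, apply Lemma \ref{lem:start} with $\epsilon=\epsilon_p$, and then Proposition \ref{prop:key}. This bounds the moments of orders $-p$ and $p+1$, uniformly over connected $U\supset K$. Any other finite connected set containing $x$ lies in such a $U$, and Jensen's inequality applies. The intermediate exponents follow.
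\end{proof}

\section{Arbitrary representations: Proof of Theorem \ref{thm:class}}\label{s:class}

We write $\bar r=(r_i)_{i\in V}$ for the holding rates of an environment $r$. In the standard representation, we set $g=G(i_0,\cdot)/G(i_0,i_0)$.

\begin{lem}\label{lem:meas}
In the standard representation, $g$ is a.s.\ a function of $\bar r$, and each $g(i)$ is integrable.
\end{lem}

\begin{proof}
Since $H_\beta G(i_0,\cdot)=\ind_{\{i_0\}}$, we have $r_i=\beta_i$ for $i\neq i_0$, and $r_{i_0}\leq\beta_{i_0}$. Thus $g(j)/g(i)\leq2\beta_i/W_{i,j}$ for $i\sim j$, which gives integrability by \eqref{eq:marg}.

Let $F=\Gh(i_0,\cdot)/\Gh(i_0,i_0)$ and $\psi^\circ=\psi-\psi(i_0)F$. The analogues of these functions in $V_n$ are $H_\beta$-harmonic on $V_n\setminus\{i_0\}$. The first equals $1$ at $i_0$ and $0$ outside $V_n$, and the second equals $0$ at $i_0$ and $1$ outside $V_n$. So $F$ and $\psi^\circ$ are functions of $(\beta_i)_{i\neq i_0}$, hence of $\bar r$. Moreover,
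\[g=F+a\psi^\circ\quad\mbox{with }a=\frac{\psi(i_0)}{2\gamma G(i_0,i_0)},\qquad\sum_jW_{i_0,j}\psi^\circ(j)=-H_\beta\psi^\circ(i_0)=\frac{\psi(i_0)}{\Gh(i_0,i_0)}.\]
If the last sum vanishes, then $g=F$. Otherwise, $a$ is determined by $2r_{i_0}=\sum_jW_{i_0,j}g(j)$.
\end{proof}

\subsection{Doob transforms of the standard environment: Proof of (i)}

Let $\sigma=(\sigma_0,\dots,\sigma_n)$ be a path from $i_0$, and $r_\sigma=\prod_{k<n}r_{\sigma_k,\sigma_{k+1}}$. In the environment $r$, the probability of following $\sigma$ with holding times in $dt_0,\dots,dt_{n-1}$, and then waiting more than $t_n$, is
\[r_\sigma e^{-\la l,\bar r\ra}dt_0\cdots dt_{n-1},\qquad\mbox{where }l_i=\sum_{k:\,\sigma_k=i}t_k.\]
Hence $\calR$ is a representation if and only if
\begin{equation}\label{eq:rep}
\int r_\sigma e^{-\la l,\bar r\ra}\calR(dr)=\int r_\sigma e^{-\la l,\bar r\ra}\calR_{st}(dr)
\end{equation}
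for all $\sigma$ and almost all $(t_k)$. By monotone convergence, \eqref{eq:rep} then holds for all $l\geq0$ supported on the range of $\sigma$.

If $(r,\varphi)$ is a pair as in (i), then $r^\varphi$ has the same holding rates as $r$, and $r^\varphi_\sigma=r_\sigma\varphi(\sigma_n)$. Conditioning on $r$ proves \eqref{eq:rep} for the distribution of $r^\varphi$. By Lemma \ref{lem:meas}, $r^\varphi$ determines $r$ through its holding rates, and then it determines $\varphi$. So the map in (i) is well defined and injective.

Conversely, let $\calR$ be a representation. We start by recovering Lemma 4.1 and Proposition 4.1 of \cite{Ger}. For a closed path $\sigma$ from $i_0$, let $u_\sigma=\prod_{k<n}2r_{\sigma_k,\sigma_{k+1}}/W_{\sigma_k,\sigma_{k+1}}$. Apply \eqref{eq:rep} with $l=0$ to $\sigma$, and to $\sigma$ followed twice. The first two moments of $u_\sigma$ under $\calR$ equal $1$, so $u_\sigma=1$ a.s. Hence $r_{i,j}=\frac12W_{i,j}h(j)/h(i)$ for a positive random function $h$ with $h(i_0)=1$.

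For any $i$, there is a path from $i_0$ to $i$ that covers a given finite set. So \eqref{eq:rep} yields
\[\int h(i)e^{-\la l,\bar r\ra}\calR(dr)=\int g(i)e^{-\la l,\bar r\ra}\calR_{st}(dr)<\infty\]
for all $i$ and all finitely supported $l\geq0$. For $i=i_0$, this shows that $\bar r$ has the same distribution under $\calR$ and $\calR_{st}$. By Lemma \ref{lem:meas}, we can thus define $g$ under $\calR$, as a function of $\bar r$. The rates $r^*_{i,j}=\frac12W_{i,j}g(j)/g(i)$ have distribution $\calR_{st}$ and holding rates $\bar r$. For general $i$, uniqueness of Laplace transforms gives $\E[h(i)\mid\bar r]=g(i)$.

Set $\varphi=h/g$. It is $r^*$-harmonic because $r$ and $r^*$ have the same holding rates. It satisfies $\varphi(i_0)=1$, $\E[\varphi(i)\mid r^*]=1$ and $r=(r^*)^\varphi$. This proves (i).

\subsection{Uniqueness and the Liouville property: Proofs of (ii) and (iii)}

By (i), uniqueness means that $\varphi\equiv1$ a.s.\ for every admissible pair.

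Suppose that $r$ is a.s.\ Liouville, and fix $j\in V$. The function
\[i\mapsto\E\big[\varphi(i)\ind_{\{\varphi(j)>1\}}\mid r\big]\]
is $r$-harmonic with values in $[0,1]$, hence constant. Comparing its values at $j$ and $i_0$ gives $\E[(\varphi(j)-1)^+]=0$. Since $\E[\varphi(j)]=1$, we get $\varphi(j)=1$ a.s.

For the converse, we use the following facts from Section 24 of \cite{Woe}. In a transient environment, the jump chain converges a.s.\ to a point $X_\infty$ of the Martin boundary. The Martin kernels $\calK(\cdot,\alpha)$ at boundary points, normalised at $i_0$, are positive and harmonic, since the graph is locally finite. If $\mu$ is the distribution of $X_\infty$ for the chain started at $i_0$, then $\int\calK(i,\alpha)\mu(d\alpha)=1$. Every bounded harmonic function has the form $\int\calK(\cdot,\alpha)f(\alpha)\mu(d\alpha)$.

Sample $r\sim\calR_{st}$, and then the chain $X$ from $i_0$. Set $\varphi=\calK(\cdot,X_\infty)=\lim_n\calK(\cdot,X_n)$ if $r$ is transient, and $\varphi\equiv1$ otherwise. This pair is admissible. If the representation is unique, then $\varphi\equiv1$ a.s., so almost every transient $r$ is Liouville. Recurrent environments are always Liouville, which completes the proof of (ii).

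Assume now that the VRJP is a.s.\ transient. Let $f$ be a bounded continuous function of finitely many coordinates. By Lemma \ref{lem:walk}, for large $n$,
\[\E\Big[f\Big(\frac{G_{V_n}(i_0,\cdot)}{G_{V_n}(i_0,i_0)}\Big)\Big]=\E\Big[\psi_{V_n}(i_0)f\Big(\frac{\psi_{V_n}}{\psi_{V_n}(i_0)}\Big)\Big].\]
We let $n\to\infty$, using \eqref{eq:GU} on the left and Theorem \ref{thm:mom} on the right. We find that $g$ has the distribution of $\psi/\psi(i_0)$ under $\psi(i_0)\nu_V^W(d\beta)$. This measure is equivalent to $\nu_V^W$. The rates $\frac12W_{i,j}\psi(j)/\psi(i)$ have the same harmonic functions as $\Delta^\psi$, so (iii) follows from (ii).

\section{Representations of the VRJP on $\Z^d$: Proof of Theorem \ref{thm:zd}}\label{s:zd}

Gerard used the local limit theorem of Andres, Deuschel and Slowik. We use their elliptic Harnack inequality, which does not require stationarity. For positive conductances $c$ on $\Z^d$, let
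\[\Theta_n(c)=\frac1{|B(0,n)|}\sum_{i\in B(0,n)}\bigg[\Big(\sum_{j\sim i}c_{i,j}\Big)^{d+1}+\Big(\sum_{j\sim i}\frac1{c_{i,j}}\Big)^{d+1}\bigg].\]

\begin{thm}[Theorem 1.3 in \cite{ADS}, with $p=q=d+1$]\label{thm:harnack}
Let $d\geq2$. For each $t>0$ there is $C_H(d,t)<\infty$ with the following property. If $n\geq1$, $\Theta_n(c)\leq t$, and $\varphi>0$ is harmonic for $c$ on $B(0,n)$, then
\[\max_{B(0,n/2)}\varphi\leq C_H(d,t)\min_{B(0,n/2)}\varphi.\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:zd}]
For constant $W$, the VRJP is either a.s.\ recurrent or a.s.\ transient. In the first case, uniqueness is known from \cite{Ger}, and also follows from Theorem \ref{thm:class} (ii). This covers $d\leq2$, by Theorem \ref{thm:mono}.

In all remaining cases $d\geq3$, and there are constants $a,b$ such that $a\leq W_e\leq b$ and the VRJP with constant conductance $a$ is a.s.\ transient. By Fatou's lemma, Theorem \ref{thm:mono}, translation invariance and Theorem \ref{thm:mom}, for $|p|\geq1$,
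\[\sup_x\E^W[\psi(x)^p]\leq\sup_U\E^a[\psi_U(0)^p]<\infty.\]
In particular $\psi>0$ a.s., and $\sup_n\E^W[\Theta_n(c^\psi)]<\infty$. By Fatou's lemma again, $\liminf_n\Theta_n(c^\psi)<\infty$ a.s.

Fix such an environment, and a sequence $n_k\to\infty$ along which $\Theta_{n_k}(c^\psi)\leq t$ for some $t$. Suppose that $\varphi\geq0$ is $\Delta^\psi$-harmonic and not constant. Then $\varphi'=\varphi-\inf\varphi$ is positive by the minimum principle, and
\[\varphi'(0)\leq C_H(d,t)\min_{B(0,n_k/2)}\varphi'\xrightarrow[k\to\infty]{}0,\]
a contradiction. So nonnegative $\Delta^\psi$-harmonic functions are constant, and nonnegative $H_\beta$-harmonic functions are multiples of $\psi$. In particular, the Martin kernel of every boundary point is the constant $1$. Since boundary points are separated by their kernels, there is only one. This proves (ii), and (i) follows from Theorem \ref{thm:class} (iii).
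\end{proof}

\section{The critical point: Proof of Theorem \ref{thm:crit}}\label{s:crit}

If the simple random walk is recurrent, then $W_c=\infty$ by Theorem \ref{thm:mono}. In this section, we assume that $\G$ is vertex-transitive and that the simple random walk is transient.

Proposition \ref{prop:key} turns a concentration estimate into moment bounds. We now show that moment bounds improve the concentration estimate. A standard continuity argument will then carry both estimates from one value of $W$ to another.

\subsection{Variance estimates using flows}

Fix a unit flow from a vertex to infinity whose energy $\calE=\sum_e\theta_e^2$ is finite. For each $z$, let $\theta^z$ be its image under an automorphism sending the source to $z$. Orient the edges, and set $df_e=f(i)-f(j)$ for $e=(i,j)$. Then $f(z)=\la\theta^z,df\ra$ for finitely supported $f$. Moreover,
\[\kappa(k):=\sup\big\{|\la\theta^z,\theta^{z'}\ra|:\ \mathrm{dist}(z,z')\geq k\big\}\xrightarrow[k\to\infty]{}0\]
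by the Cauchy--Schwarz inequality, since every edge is at distance at least $(k-1)/2$ from $z$ or from $z'$.

\begin{lem}\label{lem:flow}
Let $a>0$ and $D\geq1$. There is a sequence $\alpha_n\to0$, depending only on $\G$, $a$ and $D$, with the following property. Let $W\geq a$ be conductances, not necessarily constant, and let $U$ be a finite connected set such that $\E^W[\psi_U(z)^{\pm4}]\leq D$ for all $z\in U$. Then for all $y\in U$ and $n\geq1$,
\begin{itemize}
\item[(i)] $\E^W[(\psi_U(y)-1)^2]\leq D\calE/a$;
\item[(ii)] $\E^W[(\psi_U(y)-\psi_{U_n}(y))^2]\leq\alpha_n$, where $U_n$ is the connected component of $y$ in $U\cap B(y,n)$.
\end{itemize}
\end{lem}

\begin{proof}
For positive conductances $c$, let $v$ be the function that vanishes outside $U$ and satisfies $\sum_jc_{i,j}(v(i)-v(j))=\ind_{\{i=y\}}$ on $U$. By the maximum principle, $0\leq v\leq v(y)$. For any vertices $z_1,\dots,z_n$, we claim that
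\begin{equation}\label{eq:thomson}
t:=\min_kv(z_k)\leq\sum_e\frac{\bar\theta_e^2}{c_e},\qquad\mbox{where }\bar\theta=\frac1n\sum_{k=1}^n\theta^{z_k}.
\end{equation}
Indeed, $f=\min(v,t)$ satisfies $\sum_ec_e(df_e)^2\leq\sum_ec_e\,df_e\,dv_e=f(y)=t$, as well as $\la\bar\theta,df\ra=t$. The Cauchy--Schwarz inequality gives the claim.

For $c_{i,j}=W_{i,j}\psi_U(i)\psi_U(j)$, a direct computation gives $v(i)=\Gh_U(i,y)/(\psi_U(i)\psi_U(y))$. We use \eqref{eq:var}, then \eqref{eq:thomson} with the single vertex $y$, and then Hölder's inequality:
\[\E[(\psi_U(y)-1)^2]=\E[\psi_U(y)^2v(y)]\leq\frac1a\sum_{e=(i,j)}(\theta^y_e)^2\,\E\Big[\frac{\psi_U(y)^2}{\psi_U(i)\psi_U(j)}\Big]\leq\frac{D\calE}a.\]
This is (i).

By the martingale property and \eqref{eq:var}, the left-hand side of (ii) equals $\E[\Gh_U(y,y)-\Gh_{U_n}(y,y)]$. The function $v-\Gh_{U_n}(\cdot,y)/(\psi_U(\cdot)\psi_U(y))$ is harmonic for $c$ on $U_n$, and equals $v$ elsewhere. Its value at $y$ is thus the mean of $v$ at the point where the walk from $y$ leaves $U_n$. By Lemma \ref{lem:walk},
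\begin{equation}\label{eq:tail}
\E[(\psi_U(y)-\psi_{U_n}(y))^2]=E_y[\Psi(y)v(Y_T)].
\end{equation}
Here $T$ is the exit time of $U_n$, $v(\delta)=0$, and from now on $v$ is associated with $c_{i,j}=W_{i,j}\Psi(i)\Psi(j)$.

On $\{T<\tau\}$, the process has reached distance $n+1$ from $y$. Let $z_k$ be the first vertex that it visits at distance $k$, for $1\leq k\leq n$. The corresponding flow $\bar\theta$ is $\F_T$-measurable, and
\[\sum_e\bar\theta_e^2\leq\bar\kappa_n:=\frac2n\sum_{k=0}^{n-1}\kappa(k)\xrightarrow[n\to\infty]{}0.\]
Lemma \ref{lem:restart} gives $\Psi\geq\Psi'$ and $W'\geq W$. By Lemma \ref{lem:walk}, Hölder's inequality and Theorem \ref{thm:mono}, on $\{T<\tau,\,Y_T=z\}$ we have
\[E_y\Big[\frac1{c_{i,j}}\,\Big|\,\F_T\Big]\leq\frac1a\,\E^{W'}\Big[\frac{\psi_U(z)}{\psi_U(i)\psi_U(j)}\Big]\leq\frac Da.\]
With \eqref{eq:thomson}, this gives $E_y[t\,\ind_{\{T<\tau\}}]\leq D\bar\kappa_n/a$.

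Given $\Psi$, the values of $v$ along the jump chain stopped at $\delta$ form a nonnegative supermartingale. Once it is at most $s^2$, it later exceeds $s$ with probability at most $s$. Hence for $s>0$,
\[P_y[v(Y_T)>s]\leq\frac{D\bar\kappa_n}{as^2}+s.\]
Finally, $E_y[\Psi(y)]=\E[\psi_U(y)^2]\leq D$. Since $\Gh_U(y,y)=\psi_U(y)/C_U(y)$, Lemma \ref{lem:IG} also gives
\[E_y[\Psi(y)^2v(y)^2]=\E\big[\psi_U(y)C_U(y)^{-2}\big]=\E\big[C_U(y)^{-2}\big]\leq\E[\psi_U(y)^3]\leq D.\]
By the Cauchy--Schwarz inequality, \eqref{eq:tail} is at most $Ds+\sqrt D\,\big(D\bar\kappa_n/(as^2)+s\big)^{1/2}$. The choice $s=\bar\kappa_n^{1/3}$ proves (ii).
\end{proof}

\subsection{The continuity argument}

We write $w$ for a constant conductance and $\epsilon=\epsilon_4$, and we take $U=B(i_0,N)$ with $N$ large. If $\E^w[\psi_U(i_0)^{-4}]$ is bounded in $N$, then $\psi(i_0)>0$ a.s.\ by Fatou's lemma, and the VRJP is transient.

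For fixed $U$, $\E^W[(1-\psi_U(y))^+]$ is continuous in $W$. Indeed, the integrand is bounded, and for almost every $\beta_U$ the density in Proposition \ref{prop:cond} is continuous at a given $W$, as is $\psi_U$ where the density is positive. So Scheffé's lemma applies.

\medskip
\noindent\textit{Transience for large $w$.} Let
\[\Phi_U(w)=\max_{y\in U}\E^w[(1-\psi_U(y))^+].\]
If $\Phi_U(w)\leq\epsilon$, Proposition \ref{prop:key} with $m=0$ bounds the moments of orders $\pm4$ by a universal constant $D$. Lemma \ref{lem:flow} (i) then gives $\Phi_U(w)\leq\sqrt{D\calE/w}$. Set $w_*=4D\calE/\epsilon^2$. On $[w_*,\infty)$, the continuous function $\Phi_U$ never takes the value $\epsilon$.

As $w\to\infty$, the variables $\beta_i/w$ are tight by \eqref{eq:marg}, so $C_U(y)\to\infty$ in probability by \eqref{eq:path}. Hence $\Phi_U(w)\to0$, and therefore $\Phi_U(w_*)<\epsilon$. This gives $\E^{w_*}[\psi_U(i_0)^{-4}]\leq D$ for all $N$, so that $W_c\leq w_*$.

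\medskip
\noindent\textit{The transient phase is open.} Assume that the VRJP is transient at $w_0$. Choose $m$ and $M$ from Lemma \ref{lem:start}, applied at $w_0$ with $\epsilon/4$. By transitivity, the same choice works at every vertex. Let $K_y=B(y,m)$, and for $N\geq m$ define
\[\phi(w,U,y)=\E^{w^{K_y,M}}[(1-\psi_U(y))^+],\qquad\Phi'_U(w)=\max_{y:\,K_y\subset U}\phi(w,U,y).\]
Then $\Phi'_U(w_0)\leq\epsilon/4$.

There is $D$, independent of $N$, such that for $w\in[w_0/2,w_0]$,
\begin{equation}\label{eq:boot}
\Phi'_U(w)\leq\epsilon\quad\Longrightarrow\quad\E^w[\psi_U(z)^{\pm4}]\leq D\ \mbox{ for all }z\in U.
\end{equation}
Indeed, if $K_z\subset U$, this is Proposition \ref{prop:key}. Otherwise, a path of length at most $m$ joins $z$ to $V\setminus U$, and we use \eqref{eq:path}, \eqref{eq:marg} and Lemma \ref{lem:IG}. By Theorem \ref{thm:mono}, the bounds in \eqref{eq:boot} then hold for the conductances $w^{K_y,M}$ as well.

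Let $(\alpha_n)$ be given by Lemma \ref{lem:flow} for $a=w_0/2$ and this $D$. Fix $n\geq m$ with $\sqrt{\alpha_n}\leq\epsilon/4$. The quantity $\phi(w,B(y,n),y)$ does not depend on $y$, is continuous in $w$, and is at most $\epsilon/4$ at $w_0$. So there is $w_1\in[w_0/2,w_0)$, independent of $N$, such that it is at most $\epsilon/2$ on $[w_1,w_0]$.

Let $w\in[w_1,w_0]$ be such that $\Phi'_U(w)\leq\epsilon$. For $K_y\subset U$, Lemma \ref{lem:flow} (ii) and Jensen's inequality give
\[\phi(w,U,y)\leq\phi(w,U_n,y)+\sqrt{\alpha_n}\leq\phi(w,B(y,n),y)+\epsilon/4\leq3\epsilon/4.\]
So the continuous function $\Phi'_U$ never takes the value $\epsilon$ on $[w_1,w_0]$, and $\Phi'_U(w_1)<\epsilon$ for all $N\geq m$. By \eqref{eq:boot}, the VRJP is transient at $w_1<w_0$.

As a result, the VRJP cannot be transient at $W_c$. By Theorem \ref{thm:SZ} (iv), it is a.s.\ recurrent there, which completes the proof of Theorem \ref{thm:crit}.

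\section{Cayley graphs and regular trees: Proofs of Propositions \ref{prop:cayley} and \ref{prop:tree}}\label{s:ex}

\begin{proof}[Proof of Proposition \ref{prop:cayley}]
For $W\leq W_c$, the VRJP is recurrent by Theorem \ref{thm:crit}, so the representation is unique. Let $W>W_c$. By Theorem \ref{thm:class} (iii), we have to decide whether $\Delta^\psi$ is a.s.\ Liouville. We may take $i_0$ to be the identity.

Assume that the growth is subexponential. By Theorem \ref{thm:mom}, $\pi=\sum_jc^\psi_{i_0,j}$ is integrable. The conductances are invariant in distribution under left translations. So under $\pi\,\nu_V^W(d\beta)/\E[\pi]$, the environment seen from the walk is stationary. We use the entropy criterion of \cite{BDKY}, which extends that of \cite{BenCur}: a stationary environment is a.s.\ Liouville if the mean entropy of the position at time $n$ is $o(n)$. Here this entropy is at most $\log|B(i_0,n)|=o(n)$.

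For the second statement, we adapt the classical proof that the Liouville property implies amenability. Suppose that $\Delta^\psi$ is a.s.\ Liouville. Let $P$ be the transition matrix of the walk, and let $s$ be a generator. By the Hahn--Banach theorem, $\ind_{\{i_0\}}-\ind_{\{s\}}$ lies in the closure in $\ell^1(V)$ of $\{\mu-\mu P:\mu\in\ell^1(V)\}$. Hence the averages $P_n=\frac1n\sum_{k<n}P^k$ satisfy $\|P_n(i_0,\cdot)-P_n(s,\cdot)\|_1\to0$ a.s. Set $\mu_n=\E[P_n(i_0,\cdot)]$. By invariance and dominated convergence, $\|\mu_n-\mu_n(s^{-1}\cdot)\|_1\to0$. This is Reiter's condition, so the group is amenable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Consider first a finite connected graph containing the edge $\{i_0,i\}$ with conductance $W$. Let $i_0$ play the role of $\delta$ in Section \ref{s:wired}, and let $U$ be the set of other vertices. By \eqref{eq:GU}, $2r_{i_0,i}/W$ is distributed as $\psi_U(i)$. Since $C_U(i)\geq W$, \eqref{eq:var} bounds its second moment by $1+1/W$. This bound is preserved by mixtures and, by Fatou's lemma, by weak limits.

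On the tree, we start from the representation of Chen and Zeng \cite{CheZen}. Let $(A_j)_{j\neq i_0}$ be independent $\IG(W)$ variables, and let $h(x)$ be the product of the $A_j$ along the path from $i_0$ to $x$. Then the rates $r_{x,y}=\frac12Wh(y)/h(x)$ form a representation, and $\E[h(i)^2]=1+1/W$.

For $k\sim i_0$, let $\mathcal T_k$ be the component of $k$ after removing $i_0$. The events that the environment restricted to $\mathcal T_k$ is transient are independent and have the same probability. Since the VRJP is a.s.\ transient, a.s.\ one of them occurs. Hence a.s.\ all of them occur.

Let $q_k(x)$ be the probability, in the environment $r$, that the walk from $x$ eventually stays in $\mathcal T_k$. These functions are positive, $r$-harmonic, and sum to $1$. Given $r$, choose $J=k$ with probability $q_k(i_0)$, and set $\varphi=q_J/q_J(i_0)$. Then $\E[\varphi(x)\mid r]=1$, so the distribution of $r^\varphi$ satisfies \eqref{eq:rep} and is a representation.

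Let $u>0$ be the probability that the walk from $i$ never hits $i_0$. Then $q_i(i)=u+(1-u)q_i(i_0)>q_i(i_0)$, so $\varphi(i)$ has positive conditional variance. Therefore
\[\E\big[(2r^\varphi_{i_0,i}/W)^2\big]=\E[h(i)^2\varphi(i)^2]>\E[h(i)^2]=1+1/W.\qedhere\]
\end{proof}

\end{document}
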